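# A power saving in the number of Vassiliev invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of Vassiliev knot invariants of order at most $n$ has dimension at most $(n!)^{1-\varepsilon}$, for an absolute $\varepsilon>0$ and all large $n$. Earlier bounds saved at most an exponential factor over $n!$. The same bound holds for links and for homology spheres. We also show that, for every odd prime $p$, weight systems modulo $p$ can distinguish a chord diagram from its reverse.

## 1. Introduction

Let $\mathcal V_n$ be the space of rational Vassiliev knot invariants of order at most $n$. Finding its dimension is a basic problem of the theory [Oh, §2.5]. The best lower bound for primitive invariants is Dasbach's $e^{c\sqrt n}$, for any $c<\pi\sqrt{2/3}$ [Da]. The successive upper bounds for $\dim\mathcal V_n/\mathcal V_{n-1}$ are as follows.

| Bound | Source |
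|---|---|
| $(n-1)!$ | Chmutov–Duzhin [CD] |
| $(n-2)!/2$ | Ng [Ng] |
| $n!/1.1^n$ | Stoimenow [St] |
| $n!/(2\log 2+o(1))^n$ | Bollobás–Riordan [BR] |
| $O\big(n!\sqrt n\,(6/\pi^2)^n\big)$ | Zagier [Za] |

To my knowledge, Zagier's bound of 2001 has not been improved. Each of these bounds is $(n!)^{1-o(1)}$. On this scale they do not differ from the number of all chord diagrams, with no relations imposed. We lower the exponent.

**Theorem A.** *There is an absolute constant $\varepsilon>0$ such that, in characteristic zero, each of the following spaces has dimension at most $(n!)^{1-\varepsilon}$ for all large $n$:*

1. *the Vassiliev invariants of order at most $n$ of knots, or of links with a fixed number of components;*
2. *the span of trivalent graphs with $2n$ vertices, modulo AS and IHX;*
3. *the finite type invariants of integral homology spheres of Ohtsuki order at most $3n$.*

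The proof gives $\varepsilon=10^{-34}$, which we have not tried to optimize. The true growth rate remains open.

The connected part of the space in (2) is dual to the top-degree homology of Kontsevich's odd graph complex in loop order $g=n+1$. Borinsky [Bo] proved that for large even $g$ the total homology has dimension greater than $(cg)^g$, with $c>0$. By Theorem A, the top degree carries a superexponentially small fraction of it.

Our second result concerns orientation. The *odd Vassiliev conjecture* says that over $\mathbb Q$ every chord diagram equals its reverse modulo the four-term relation (4T). Equivalently, rational Vassiliev invariants never distinguish a knot from its inverse. Moskovich–Ohtsuki [MO] proved it at three loops and Kuperberg [Ku] at four. We show that its integral form is false.

**Theorem B.** *For every odd prime $p$ there is an $\mathbb F_p$-valued function on chord diagrams that satisfies the 4T and 1T relations and takes different values on some diagram and its reverse.*

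The group of integral chord diagrams modulo 4T has been conjectured to be torsion-free [Oh, §2]. Theorem B shows that the two conjectures cannot both hold: if the odd Vassiliev conjecture is true, this group has $p$-torsion for every odd $p$. We do not claim that these weight systems integrate to knot invariants.

**Outline of the proof of Theorem A.** We filter Jacobi diagrams by their families of disjoint short cycles. In the associated graded space, the edges leaving one such cycle commute. A two-loop relation (§3) restricts how edges can be exchanged between two nearby cycles of equal length. For a large cluster of cycles, this leaves only small representations of the symmetric group (§4).

The value of a weight system on a diagram is therefore a signed average over shuffles within a cluster, with small coefficients. We arrange the clusters along a graph of large girth (§5) and shuffle repeatedly. This spreads each value over $n^{cn}$ diagrams, which bounds the dimension (§6).

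Theorem B is proved independently in §7.

## 2. Reduction to a spreading estimate

A *diagram* is a finite graph with univalent and trivalent vertices and a cyclic order at each trivalent vertex. Loops and multiple edges are allowed. The univalent vertices, called *legs*, are coloured from a fixed finite set, and there may be none. Isomorphisms preserve cyclic orders and colours. A *cycle* is an embedded circle, and its length is its number of vertices.

Let $\mathcal D_n$ be the set of isomorphism classes of connected diagrams with $2n$ vertices. Let $\mathcal W_n\subset\mathbb R^{\mathcal D_n}$ be the space of functions satisfying AS and IHX. We extend these functions by zero to disconnected diagrams.

Fix
$$\gamma=10^{-7},\qquad K=10^{30},\qquad \eta=\frac1{1000K}.$$
Logarithms are natural. The letter $B$ denotes constants depending only on the number of colours. We shall prove
$$\dim\mathcal W_n\le B^n\,n^{(1-\eta/2)n}.\tag{1}$$
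After enlarging $B$, it suffices to do this for large $n$.

**Why (1) implies Theorem A.** Summing over compositions of $n$ gives a bound of the same form for possibly disconnected diagrams modulo AS and IHX. This proves (2).

Invariants of links of order $n$, modulo those of lower order, embed in the dual of the degree $n$ space of diagrams with one colour for each component [BN1, BN2]. For homology spheres, the graded pieces vanish in orders not divisible by three, and in order $3n$ they embed in the dual of the space in (2) [GO]. Summing over degrees and using Stirling's formula gives Theorem A for any $\varepsilon<\eta/2$.

### Discarding rare diagrams

Let $u(\Gamma)$ be the number of legs of $\Gamma$. Let $\beta(\Gamma)$ be the largest first Betti number of a subgraph whose components each have at most $\sqrt n$ vertices.

**Lemma 1.** *At most $B^n n^{n-u-\beta/2}$ elements of $\mathcal D_n$ have given values of $u$ and $\beta$.*

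*Proof.* Choose a subgraph $F$ attaining $\beta$, and a spanning tree of $\Gamma$ containing a spanning tree of each component of $F$. Cut the $n+1-u$ edges outside the tree. Record the resulting plane tree with its loose half-edges, its colours, and marks on the edges and half-edges of $F$. There are at most $B^n$ such records.

It remains to pair the loose half-edges, one at a time. There are at most $3\sqrt n$ choices of partner for each of the $\beta$ cut edges of $F$, and at most $6n$ for each other cut edge. ∎

Call $\Gamma$ *good* if $u(\Gamma)\le\eta n$ and $\beta(\Gamma)\le\eta n$. By Lemma 1,
$$|\mathcal D_n|\le B^nn^n,\qquad \#\{\Gamma\text{ not good}\}\le B^nn^{(1-\eta/2)n}.\tag{2}$$
A good diagram contains at most $\eta n+2\sqrt n\le2\eta n$ vertex-disjoint cycles.

### The filtration

The *type* of a family of vertex-disjoint cycles is the sequence whose $k$-th term counts its members of length $k$. Order types lexicographically, starting with $k=1$. The type of a diagram is the largest type of a family in it.

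Let $\mathcal D^\tau\subset\mathcal D_n$ consist of the diagrams of type $\tau$. Let $\mathcal W^\tau\subset\mathcal W_n$ consist of the functions vanishing on all diagrams of type greater than $\tau$. These subspaces filter $\mathcal W_n$, so
$$\dim\mathcal W_n=\sum_\tau\dim\big(\mathcal W^\tau|_{\mathcal D^\tau}\big).\tag{3}$$

**Proposition 2 (spreading).** *Let $n$ be large and let $\Gamma\in\mathcal D^\tau$ be good. There are real numbers $\alpha(\Gamma,\Gamma')$, for $\Gamma'\in\mathcal D^\tau$, such that*
$$w(\Gamma)=\sum_{\Gamma'}\alpha(\Gamma,\Gamma')\,w(\Gamma')\quad\text{for all }w\in\mathcal W^\tau,
\qquad \sum_{\Gamma'}\alpha(\Gamma,\Gamma')^2\le n^{-\gamma n/50}.$$

*Proof of (1) from Proposition 2.* Complete $\alpha$ to a square matrix on $\mathcal D^\tau$, using rows of the identity matrix for the diagrams that are not good. This matrix fixes $\mathcal W^\tau|_{\mathcal D^\tau}$ pointwise. The dimension of a pointwise fixed subspace is at most the sum of the squares of the matrix entries. Hence (2) and (3) give
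$$\dim\mathcal W_n\le B^nn^{(1-\eta/2)n}+B^nn^{(1-\gamma/50)n}.$$
Since $\eta/2<\gamma/50$, this proves (1). ∎

## 3. A two-loop relation

The next proof uses the standard description of identical legs by polynomials; see [MO, Ku].

**Lemma 3.** *Let $\Theta$ be a connected diagram with first Betti number two and $q$ distinctly labelled legs. Let $A$ be a set of its legs with*
$$2q-|A|\le3k-7.$$
*Then, modulo AS and IHX, the sum of $\Theta$ over all permutations of the labels in $A$ is a linear combination of diagrams containing a cycle of length less than $k$.*

*Proof.* Give all legs in $A$ the same label $x$. It suffices to express this diagram in the required form, since summing over all ways of restoring the labels respects AS and IHX.

The diagram is a theta graph or a dumbbell, with rooted trees attached along its edges. In a dumbbell, IHX moves all trees off the bridge. One more IHX, on the bridge, then gives two theta graphs. So we may assume that we have a theta graph with $t$ attached trees. We use induction on $t$.

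If some tree has at least two leaves, all labelled $x$, the diagram vanishes by AS. Otherwise, let $a$ of the trees be single $x$-legs, and put $b=t-a$. Each of the other $b$ trees contains a leg outside $A$. Thus
$$a+2b=t+b\le q+(q-|A|)\le3k-7.$$

Exchanging two neighbouring trees on an arc of the theta graph changes the diagram by one with $t-1$ trees. By induction we may ignore such terms. Fix the $b$ other trees, with $b_i$ of them on the $i$-th arc. Orient the three arcs from one vertex of the theta graph to the other.

Write $p_1^{a_1}p_2^{a_2}p_3^{a_3}$ for the diagram with $a_i$ legs $x$ attached on the left of the $i$-th arc. IHX at a vertex of the theta graph gives the relation $p_1+p_2+p_3=0$. So these diagrams span a quotient of $\operatorname{Sym}^aL$, where
$$L=\langle p_1,p_2,p_3\rangle/(p_1+p_2+p_3).$$

The cycle avoiding the $i$-th arc has length $2+t-a_i-b_i$. This is less than $k$ as soon as
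$$a_i\ge n_i:=t+3-k-b_i.$$
If some $n_i\le0$, we are done. Otherwise it suffices to show that the multiples of $p_1^{n_1},p_2^{n_2},p_3^{n_3}$ span $\operatorname{Sym}^aL$. We have
$$n_1+n_2+n_3=3a+2b+9-3k\le2a+2.$$

Suppose a functional $\phi$ kills all these multiples. The binary form $p\mapsto\phi(p^a)$ has degree $a$ and vanishes to order at least $a+1-n_i$ at $[p_i]\in\mathbb P(L)$. These three points are distinct, and the orders sum to at least $a+1$. Hence $\phi=0$. ∎

## 4. From pairs to clusters

Write $\mathfrak S(S)$ for the symmetric group on $S$, and $d_\lambda$ for the dimension of the irreducible representation of shape $\lambda$. We use Young's rule and Frobenius's formula. The latter says that the sum of all transpositions acts on $\lambda$ by the scalar
$$c(\lambda)=\tfrac12\Big(\sum_i\lambda_i^2-\sum_j(\lambda_j')^2\Big),$$
where the $\lambda'_j$ are the column lengths.

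**Lemma 4.** *Let $S=S_1\sqcup\dots\sqcup S_h$ with all $|S_i|=\kappa\ge1$, and let $s\ge0$ be an integer. Consider functions $\varphi:\mathfrak S(S)\to\mathbb R$ such that, for every $\sigma$:*

* *(i) $\varphi(\rho\sigma)=\varphi(\sigma)$ for every $i$ and every $\rho\in\mathfrak S(S_i)$;*
* *(ii) $\sum_{\rho\in\mathfrak S(A)}\varphi(\rho\sigma)=0$ whenever $A\subset S_i\cup S_j$ and $|A|=\kappa+s+1$.*

*Put $Q=(2\kappa)^{\kappa h}h^{2h(s^2+s)}$. For every $S'\subset S$ there are coefficients $\xi(\sigma)$, independent of $\varphi$, with*
$$\varphi(1)=\sum_{\sigma\in\mathfrak S(S')}\xi(\sigma)\varphi(\sigma),\qquad |\xi(\sigma)|\le\frac{Q^2}{|S'|!}.$$

*Proof.* View $\varphi$ as a vector in the left regular representation. Each isotypic component $\varphi_\lambda$ also satisfies (i) and (ii). Suppose that $\varphi_\lambda\ne0$. By (i), $\lambda$ has at most $h$ rows.

Decompose $\varphi_\lambda$ orthogonally into isotypic components for $\mathfrak S(S_i\cup S_j)$, where $i\neq j$. By (i), only shapes $(\kappa+t,\kappa-t)$ occur. The common kernel of the symmetrizers in (ii) for this pair is a subrepresentation. It contains no shape with $t>s$, because such a shape has a nonzero $\mathfrak S(A)$-invariant vector. Hence $t\le s$.

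On the component of $\varphi_\lambda$ indexed by $t$, the sum of the transpositions between $S_i$ and $S_j$ acts by
$$c(\kappa+t,\kappa-t)-2\tbinom\kappa2=t^2+t-\kappa\le s^2+s-\kappa.$$
Take inner products with $\varphi_\lambda$ and sum over the pairs $i<j$. This gives
$$c(\lambda)\le h\tbinom\kappa2+\tbinom h2(s^2+s-\kappa).$$
Since $\sum\lambda_i^2\ge h\kappa^2$ and $\sum\lambda'_j=h\kappa$, we obtain
$$\sum_j\lambda_j'(h-\lambda_j')\le h^2(s^2+s).\tag{4}$$

Call a shape of size $h\kappa$ *admissible* if it has at most $h$ rows and satisfies (4). Call a column *long* if its length exceeds $h/2$. An admissible shape has fewer than $2\kappa$ long columns. By (4), it has at most $2h(s^2+s)$ boxes outside them.

Encode a standard tableau of admissible shape as follows. For each entry, record its column if that column is long, and a star otherwise. For each starred entry, also record its row. These data determine the tableau, including its shape. Therefore
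$$\sum_{\lambda\text{ admissible}}d_\lambda\le Q.$$

Let $\mu$ range over the irreducible representations of $\mathfrak S(S')$ that occur in the restriction of an admissible $\lambda$. Then $\sum d_\mu\le Q$, and the sum of their central idempotents fixes $\varphi$. Its coefficients are
$$\xi(\sigma)=\frac1{|S'|!}\sum_\mu d_\mu\chi_\mu(\sigma).$$
The bound follows from $|\chi_\mu|\le d_\mu$. ∎

## 5. Organizing cycles into clusters

In §§5–6, fix a good diagram $\Gamma$ of type $\tau$, and a family $\mathcal C$ of disjoint cycles of that type. Let $V$ be the set of trivalent vertices. Let $R_k\subset V$ consist of the vertices lying on no member of $\mathcal C$ of length less than $k$. We identify vertex sets with their induced subgraphs. By the maximality of $\tau$, the graph $R_k$ has no cycle of length less than $k$.

**Lemma 5.** *There are subgraphs $G_k\subset R_k$, for $k\ge K$, with the following properties. Let $\mu_k$ count the $k$-cycles of $\mathcal C$ meeting $G_k$, and call $k\geq K$ **rich** if $\mu_k\ge n/k^3$.*

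* *(a) $\sum_{k\text{ rich}}k\mu_k\ge n/10$.*
* *(b) Every $X\subset G_k$ with $|X|\le\sqrt n$ sends at least $|X|/8$ edges to $G_k\setminus X$.*
* *(c) Rich $k$ satisfy $k=O(\log n)$, with an absolute constant.*

*Proof.* Write $E(X)$ for the number of edges inside $X$. Take a maximal disjoint family of sets $X\subset V$ with $|X|\le\sqrt n$ and $E(X)>\frac98|X|$, and let $Y$ be its union. Then $|Y|\le8\beta(\Gamma)\le8\eta n$.

Put $\delta(X)=E(X)-\frac54|X|$. Let $G_k$ maximize $\delta$ among the subsets of $R_k\setminus Y$.

(a) We have $\delta(V)=n/2-3u(\Gamma)/4$, and deleting a vertex lowers $\delta$ by less than $2$. Since $|\mathcal C|\le2\eta n$,
$$\delta(G_K)\ge n/2-\eta n-2(8\eta n+2K\eta n)\ge2n/5.$$
Deleting the $k$-cycles of $\mathcal C$ from $G_k$ shows that $\delta(G_{k+1})\ge\delta(G_k)-2k\mu_k$. For $k>2n$ the graph $R_k$ is a forest, so $\delta(G_k)=0$. Thus $\sum_{k\ge K}k\mu_k\ge n/5$. The values of $k$ that are not rich contribute at most $n/(K-1)$.

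(b) Compare $G_k$ with $G_k\setminus X$. By maximality, every $X\subset G_k$ meets at least $\frac54|X|$ edges of $G_k$. If $|X|\le\sqrt n$, at most $\frac98|X|$ of them lie inside $X$, because $X$ avoids $Y$.

(c) The same comparison shows that $G_k$ has minimum degree at least two and has no path of five vertices of degree two. So the number of non-backtracking paths from a vertex at least doubles every five steps. As $G_k$ is nonempty and has at most $2n$ vertices, it contains a cycle of length $O(\log n)$. ∎

Let $P$ be the symmetric random walk on $G_k$ that crosses each incident edge with probability $1/6$ and otherwise stays put. We claim that
$$P^t(x,y)\le e^{-t/2304}\qquad\text{for }t\le\tfrac13\log n.\tag{5}$$

This is the usual Cheeger argument. Let $g$ be a function supported on at most $\sqrt n$ vertices. Applying (b) to the level sets of $g^2$, and then Cauchy–Schwarz, gives
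$$\tfrac18\|g\|^2\le\sum_{\text{edges }xy}|g(x)^2-g(y)^2|\le\sqrt6\,\|g\|\Big(\sum_{\text{edges }xy}(g(x)-g(y))^2\Big)^{1/2}.$$
Hence $0\le\langle g,Pg\rangle\le(1-\frac1{2304})\|g\|^2$. A ball of radius $t$ has at most $4^t\le\sqrt n$ vertices. Restricting $P$ to this ball proves (5).

For rich $k$, define the following quantities, which depend on $k$:
$$r=\lceil5\cdot10^5\log k\rceil,\qquad f=200(r+1),\qquad s=f+4r,\qquad T=\Big\lfloor\frac{\gamma\log n}{\log k}\Big\rfloor.$$
Since $k\ge10^{30}$,
$$202(r+1)\le k/10,\qquad 4r(s^2+s)\le k.\tag{6}$$
By Lemma 5(c), for large $n$ we also have, uniformly in $k$,
$$T\ge1,\qquad4rT\le\tfrac13\log n,\qquad k^T\le n^\gamma,\qquad k^{-32T}\le n^{-31\gamma}.\tag{7}$$

**Lemma 6.** *For each rich $k$ there is a bipartite graph $\mathcal H_k$ whose edges are $m_k\ge\mu_k/5$ distinct $k$-cycles of $\mathcal C$, and a set $U_k\subset R_k$, with the following properties. Call these cycles **active**, and call the vertices of $\mathcal H_k$ **hubs**.*

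* *(a) Every hub has degree between $4k^{64}$ and $4^r$.*
* *(b) $\mathcal H_k$ has no cycle of length at most $2T$.*
* *(c) $|U_k|\le2(r+1)m_k$, and each active $k$-cycle has at most $f$ vertices in $U_k$.*
* *(d) Two active cycles with a common hub are joined in $\Gamma$ by a path of length at most $2r$ with all its vertices in $U_k$.*

*Proof.* Put $M=k^{70}$, so that $e^{-r/2304}\le M^{-3}$. Choose independent random sets $Z_1,Z_2\subset G_k$, including each vertex independently with probability $1/M$.

On each of the $\mu_k$ cycles $C$, choose a vertex $x_C\in G_k$. For each $C$ and each $j\in\{1,2\}$, run $M$ independent $P$-walks of length $r$ from $x_C$. Select the first that ends in $Z_j$, if there is one. If both selections succeed, make $C$ an edge between the two endpoints, regarded as vertices of $Z_1\sqcup Z_2$.

By (5), the $M$ endpoints for a given $(C,j)$ are distinct with probability at least $1-1/M$. So each selection succeeds with probability at least $(1-1/M)(1-1/e)\ge1/2$. The two selections for $C$ are independent. The expected number of edges is therefore at least $\mu_k/4$.

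We now make three deletions.

*Short cycles.* Consider a prescribed cycle of length $2L$ in the bipartite graph, with $1\le L\le T$. Its hubs are all present with probability $M^{-2L}$. For each of its $4L$ incidences $(C,z)$, one of the relevant walks must end at $z$, which has probability at most $MP^r(x_C,z)$. These requirements are independent. Summing and using (5) and (7), the expected number of cycles of length $2L$ is at most
$$M^{2L}\sum_CP^{4rL}(x_C,x_C)\le\mu_kM^{-10L}.$$
Delete one edge from each such cycle. The expected total loss is at most $\mu_k/100$.

*Heavily visited cycles.* The selected walks visit at most $2(r+1)\mu_k$ vertices. Delete each $C$ with more than $f$ visited vertices. The cycles are disjoint, so the loss is at most $\mu_k/100$.

*Small degrees.* Repeatedly delete hubs of degree less than $4k^{64}$. The expected number of hubs is at most $4n/M\le4\mu_k/k^{67}$. So the expected number of edges lost is at most $16\mu_k/k^3\le\mu_k/100$.

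In some outcome, at least $\mu_k/5$ edges survive. Let $U_k$ consist of the vertices on their selected walks. A hub has degree at most $4^r$, because the corresponding vertices $x_C$ are distinct and lie within distance $r$ of it. The other properties hold by construction. ∎

## 6. Proof of Proposition 2

### Step 1: slots

A *slot* is a half-edge that starts on an active cycle and is not part of that cycle. By Lemmas 5 and 6, the number of slots is
$$N=\sum_{k\text{ rich}}km_k\ge n/50.$$

Let $\pi$ be a permutation of the slots, extended by the identity to all other half-edges. Define $\pi\Gamma$ by keeping the vertices, half-edges and cyclic orders of $\Gamma$, and replacing each edge $\{a,b\}$ by $\{\pi a,\pi b\}$. Every $\pi\Gamma$ contains the family $\mathcal C$.

On each active $k$-cycle $C$, choose a set $S_C$ of $\kappa=k-f$ slots at vertices outside $U_k$. Call a slot *free* if it lies in some $S_C$ and its vertex lies in no $U_l$. By Lemma 6(c) and (6), the number of slots that are not free is at most
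$$\sum_k\big(f+2(r+1)\big)m_k\le N/10.\tag{8}$$

### Step 2: the identity at one hub

Fix $w\in\mathcal W^\tau$ and a permutation $\pi$ of the free slots. Let $z$ be a hub of $\mathcal H_k$, of degree $h$. Let $S$ be the union of the sets $S_C$ over the cycles at $z$. We check that
$$\varphi(\sigma)=w(\sigma\pi\Gamma),\qquad\sigma\in\mathfrak S(S),$$
satisfies the hypotheses of Lemma 4.

Both checks use the same observation. Suppose a diagram contains all members of $\mathcal C$ of length less than $k$, and a further cycle of length less than $k$ disjoint from them. Then its type exceeds $\tau$, so $w$ vanishes on it.

For (i), use AS to put all slots of $C$ on the same side. This introduces a sign independent of the permutation. By IHX, exchanging two neighbouring slots changes the diagram by one in which $C$ is shortened to length $k-1$. The function $w$ vanishes on that term. These exchanges generate all permutations of the slots of $C$.

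For (ii), take two cycles $C,C'$ at $z$. The path from Lemma 6(d) survives in $\sigma\pi\Gamma$, since no half-edge at a vertex of $U_k$ has moved. Shorten it so that its interior avoids $C$ and $C'$, and let $l\le2r$ be its length.

The two cycles and this path form a dumbbell with vertices in $R_k$. Regard all other half-edges at its vertices as legs. There are $q=2k+l-3$ legs, and they include $S_C\cup S_{C'}$. If $|A|=\kappa+s+1=k+4r+1$, then $2q-|A|\le3k-7$. Lemma 3 now gives (ii).

Apply Lemma 4 with $S'$ the set of free slots at $z$. By $h\le4^r$ and (6),
$$e^{kh}Q^2\le\big(4ek^2\cdot4^{4r(s^2+s)/k}\big)^{kh}\le k^{3kh}.$$
Also $1/|S'|!\le e^{kh}(kh)^{-|S'|}$. We obtain coefficients $\xi_z$, independent of $w$ and $\pi$, such that
$$w(\pi\Gamma)=\sum_{\sigma\in\mathfrak S(S')}\xi_z(\sigma)\,w(\sigma\pi\Gamma),\qquad|\xi_z(\sigma)|\le k^{3kh}(kh)^{-|S'|}.\tag{9}$$

### Step 3: repeated shuffling

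For each rich $k$, perform $T$ rounds. In odd rounds apply (9) at every hub on the first side of $\mathcal H_k$. In even rounds apply it at every hub on the second side. The result is
$$w(\Gamma)=\sum_\omega c_\omega\,w(\pi_\omega\Gamma).$$
Here $\omega$ lists the permutations chosen, $\pi_\omega$ is their composite, and $c_\omega$ is the product of their coefficients.

For $\Gamma'\in\mathcal D^\tau$, put
$$\alpha(\Gamma,\Gamma')=\sum_{\omega:\ \pi_\omega\Gamma\cong\Gamma'}c_\omega.$$
Any $\pi_\omega\Gamma$ outside $\mathcal D^\tau$ is disconnected or has larger type, so it contributes zero. This proves the identity in Proposition 2.

To estimate the coefficients, place a particle on each free slot and let the particles move *independently*. In each round, a particle jumps to a uniformly chosen slot among all $kh$ slots at the hub being used.

Each $\omega$ prescribes a trajectory for every particle, and distinct $\omega$ prescribe distinct families of trajectories. Let $\mathbb P(\omega)$ be the probability of that family. It is the product of the factors $(kh)^{-|S'|}$ in (9). By (7),
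$$|c_\omega|\le\mathbb P(\omega)\prod_kk^{3Tkm_k}\le n^{3\gamma N}\,\mathbb P(\omega).\tag{10}$$
In particular,
$$\sum_{\Gamma'}|\alpha(\Gamma,\Gamma')|\le n^{3\gamma N}.\tag{11}$$

Next we bound the probability that one particle ends at a prescribed slot. The successive cycles it chooses are the edges of a simple random walk of length $T$ on $\mathcal H_k$. Its final slot determines the final hub.

By Lemma 6(b), all such walks ending at that hub lift to walks with one common endpoint in the universal covering tree. To reach this endpoint, at least $T/2$ steps must go towards it. Each step does so with conditional probability at most $1/(4k^{64})$. Hence
$$\mathbb P(\text{a given particle ends at a given slot})\le2^T(4k^{64})^{-T/2}=k^{-32T}\le n^{-31\gamma}.\tag{12}$$

### Step 4: no isomorphism class is likely

Fix $\Gamma'$. An isomorphism $\pi\Gamma\to\Gamma'$ preserves cyclic orders. So its restriction $\psi$ to the active cycles and their slots is determined by the image of one half-edge from each cycle. There are at most $N/K$ active cycles, and hence at most $(6n)^{N/K}$ possibilities for $\psi$. Fix one.

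Remove the active cycles, as closed subsets, from $\Gamma$. Each slot lies in one component of what remains. Suppose that slots $a$ and $b$ lie in the same component, and fix a path between them there. In every $\pi\Gamma$, the same sequence of left and right turns leads from $\pi a$ to $\pi b$.

If $\psi$ extends to an isomorphism $\pi\Gamma\to\Gamma'$, these turns lead from $\psi(\pi a)$ to $\psi(\pi b)$ in $\Gamma'$. Thus, for fixed $\Gamma'$ and $\psi$, the slot $\pi a$ determines $\pi b$.

A component with only one slot contains a leg or a cycle. As $\Gamma$ is good, there are at most $3\eta n\le N/10$ such components. Choose a representative slot in every component. At least $9N/20$ slots are not representatives. By (8), at least $N/4$ of them are free.

Condition on the trajectories of the free representatives; the other representatives do not move. For $\psi$ to extend, at least $N/4$ further particles must end at prescribed slots. By independence, (10) and (12),
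$$|\alpha(\Gamma,\Gamma')|\le n^{3\gamma N}\,(6n)^{N/K}\,n^{-31\gamma N/4}.$$
Multiplying by (11) gives
$$\sum_{\Gamma'}\alpha(\Gamma,\Gamma')^2\le n^{(6\gamma+2/K-31\gamma/4)N}\le n^{-\gamma N}\le n^{-\gamma n/50}.$$
This proves Proposition 2, and with it Theorem A. ∎

## 7. Proof of Theorem B

We use divergence-free vector fields in dimension three, that is, a modular Lie algebra of special Cartan type. Its invariant form is the analogue of helicity, which changes sign when the orientation of space is reversed.

### The Lie algebra

Let $\mathbb K=\mathbb F_{p^3}$ and $A=\mathbb F_p^3\subset\mathbb K^3$. Use the standard dot and cross products on $\mathbb K^3$. For $a\in A$ and $v\in\mathbb K^3$, let $z^av$ be the derivation $z^b\mapsto(v\cdot b)z^{a+b}$ of the group algebra $\mathbb K[A]$. Put
$$\mathfrak g=\bigoplus_{a\ne0}\mathfrak g_a,\qquad\mathfrak g_a=\{z^av:v\cdot a=0\}.$$
This is a Lie algebra, because on $\mathfrak g$
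$$[z^av,z^bw]=z^{a+b}\big((v\cdot b)w-(w\cdot a)v\big)=z^{a+b}\big((v\times w)\times(a+b)\big).\tag{13}$$

The map $y\mapsto y\times a$ has kernel $\mathbb Ka$ and image $a^\perp$. Pair $\mathfrak g_a$ with $\mathfrak g_{-a}$ by
$$\langle z^a(y\times a),\,z^{-a}v\rangle=y\cdot v,$$
and let all other pairings be zero. This form is well defined, nondegenerate and symmetric. It is invariant, since (13) gives
$$\langle[z^av,z^bw],z^cy\rangle=\det(v,w,y)\qquad\text{when }a+b+c=0.$$
The map $\iota(z^av)=-z^{-a}v$ is a Lie algebra automorphism that *negates* the form.

Choose an additive isomorphism $\chi:A\to\mathbb K$. Let $H$ be the skew derivation acting on $\mathfrak g_a$ by $\chi(a)$. Form the usual double extension
$$\hat{\mathfrak g}=\mathbb KH\oplus\mathfrak g\oplus\mathbb KH^*.$$
Here $H^*$ is central, $[H,x]=Hx$, and the bracket of $x,y\in\mathfrak g$ acquires the extra term $\langle Hx,y\rangle H^*$. The form extends to a nondegenerate invariant form in which $H$ and $H^*$ are isotropic and orthogonal to $\mathfrak g$, with $\langle H,H^*\rangle=1$.

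### A nonzero diagram with an odd number of legs

Let $a,b\in A$ be linearly independent. Take dual bases $(e_j)$ of $\mathfrak g_b$ and $(e^j)$ of $\mathfrak g_{-b}$. Define an operator on $\mathfrak g_a\cong a^\perp$ by
$$\Omega_b(x)=\sum_j[e^j,[e_j,x]].$$
For $w,w'\in b^\perp$, formula (13) gives
$$[z^{-b}w',[z^bw,z^av]]=z^a\Big((w\cdot a)(w'\cdot a)v+(v\cdot b)\big((w\cdot a)w'-(w'\cdot a)w\big)\Big).$$

Identify both $\mathfrak g_b$ and $\mathfrak g_{-b}$ with the plane $b^\perp$. Their pairing then becomes alternating. So $\sum e_j\otimes e^j$ is a nonzero multiple of $w\otimes w'-w'\otimes w$, for any basis $w,w'$ of $b^\perp$. Take $w'=a\times b$ and $w\cdot a=1$. Since $p$ is odd, $\Omega_b$ is a nonzero multiple of
$$v\longmapsto(v\cdot b)\,a\times b.$$

Now take $a=(0,0,1)$, $b_1=(1,0,0)$, $b_2=(0,1,0)$ and $b_3=(1,1,0)$. Then $\operatorname{tr}(\Omega_{b_1}\Omega_{b_2}\Omega_{b_3})$ is a nonzero multiple of
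$$\det(a,b_1,b_2)\det(a,b_2,b_3)\det(a,b_3,b_1)\ne0.$$

Up to sign, this trace is the Lie algebra contraction of a necklace of three bubbles, that is, a hexagon with alternate edges doubled. Each of its nine oriented edges carries the projector onto some $\mathfrak g_c$ with $c\ne0$. On $\hat{\mathfrak g}$, that projector is
$$1-(\operatorname{ad}H-\chi(c))^{p^3-1}.$$

A leg evaluated at $x$ inserts $\operatorname{ad}x$ on its edge. Expanding the projectors therefore gives a $\mathbb K$-linear combination $D$ of necklaces with legs. Its value $D(H)$, with $H$ on every leg, is nonzero.

Replacing $H$ by $-H$ negates every edge label $c$. Conjugation by $\iota$ sends $\Omega_b$ on $\mathfrak g_a$ to $-\Omega_{-b}$ on $\mathfrak g_{-a}$. There are three bubbles, so
$$D(-H)=-D(H)\ne0.$$
Hence some single diagram $D_0$ with an odd number $u$ of legs has $D_0(H)\ne0$.

### Passing to chord diagrams

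Let $W$ be the universal weight system of $\hat{\mathfrak g}$, with values in $U=U(\hat{\mathfrak g})$. Its standard construction [BN1], and the STU and 4T relations for it, hold over any field.

Attach the legs of $D_0$ to an oriented circle in any order. Use STU to write the result as an integral combination $\Delta$ of chord diagrams. The top Poincaré–Birkhoff–Witt symbol of $W(\Delta)$ is the nonzero polynomial $D_0(x)$, of degree $u$.

Reversing a chord diagram corresponds to applying the antipode of $U$. The antipode multiplies this symbol by $(-1)^u=-1$. So if $\overline\Delta$ is the reverse of $\Delta$, then $W(\Delta)-W(\overline\Delta)$ has top symbol $2D_0$, which is nonzero at $H$.

Let $J\subset U$ be the ideal generated by the quadratic Casimir element. The top symbol of any nonzero element of $J$ is divisible by $\langle x,x\rangle$, and so vanishes at $H$. Thus $W(\Delta)-W(\overline\Delta)\notin J$.

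Choose an $\mathbb F_p$-linear functional on $U$ that kills $J$ but not this difference. Its composite with $W$ satisfies 4T. It satisfies 1T, because an isolated chord contributes a factor of the Casimir element. It separates $\Delta$ from $\overline\Delta$, and therefore separates some chord diagram from its reverse. ∎

## References

* [BN1] D. Bar-Natan, *On the Vassiliev knot invariants*, Topology 34 (1995), 423–472.
* [BN2] D. Bar-Natan, *Vassiliev homotopy string link invariants*, J. Knot Theory Ramifications 4 (1995), 13–32.
* [Bo] M. Borinsky, *On the Euler characteristic of the commutative graph complex and the top weight cohomology of $\mathcal M_g$*, with an appendix by D. Zagier, arXiv:2405.04190.
* [BR] B. Bollobás and O. Riordan, *Linearized chord diagrams and an upper bound for Vassiliev invariants*, J. Knot Theory Ramifications 9 (2000).
* [CD] S. Chmutov and S. Duzhin, *An upper bound for the number of Vassiliev knot invariants*, J. Knot Theory Ramifications 3 (1994).
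* [Da] O. Dasbach, *On the combinatorial structure of primitive Vassiliev invariants, III: a lower bound*, Commun. Contemp. Math. 2 (2000), 579–590.
* [GO] S. Garoufalidis and T. Ohtsuki, *On finite type 3-manifold invariants III: manifold weight systems*, Topology 37 (1998).
* [Ku] G. Kuperberg, *Odd Vassiliev invariants vanish at four loops*, arXiv:2608.11334.
* [MO] D. Moskovich and T. Ohtsuki, *Vanishing of 3-loop Jacobi diagrams of odd degree*, arXiv:math/0511602.
* [Ng] K. Y. Ng, *Groups of ribbon knots*, Topology 37 (1998).
* [Oh] T. Ohtsuki (ed.), *Problems on invariants of knots and 3-manifolds*, arXiv:math/0406190.
* [St] A. Stoimenow, *Enumeration of chord diagrams and an upper bound for Vassiliev invariants*, J. Knot Theory Ramifications 7 (1998).
* [Za] D. Zagier, *Vassiliev invariants and a strange identity related to the Dedekind eta-function*, Topology 40 (2001).
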